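\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\newcommand{\ve}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fU}{\mathfrak{U}}

\begin{document}

\title{Non-existence of 2D frozen percolation and forest fires,\\ without planarity}
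\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In frozen percolation, clusters stop growing when they become infinite. On the binary tree this produces self-organized criticality. On planar lattices the process does not exist (Benjamini and Schramm), and neither does the corresponding forest fire (Kiss, Manolescu and Sidoravicius). Both proofs use the fact that a path cannot cross a circuit without meeting it.

We show that these results do not depend on planarity. They hold, for sites and for bonds, on every doubly periodic graph with a rotational symmetry of order $3$ or $4$. This includes all slabs $\ZZ^2\times\{0,\dots,k\}^{d-2}$, and $\ZZ^2$ with edges of any bounded length. On these graphs, removing a supercritical infinite cluster, however thin, raises the percolation threshold by a fixed amount, although paths are free to pass over that cluster. We also obtain a bound for finite-parameter processes which is uniform in the boundary rules.
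\end{abstract}

\section{Introduction}

\subsection{Frozen percolation and planarity}

A system displays self-organized criticality (SOC) when its own dynamics brings it to a critical state and holds it there. Frozen percolation, due to Aldous \cite{Al}, is one of the few models where this can be proved. Each site $v$ of a graph receives an independent time $\tau_v$, uniform on $[0,1]$. It is white initially, and it turns black at time $\tau_v$ unless it is then adjacent to an infinite black cluster. Aldous constructed the bond version on the binary tree, and showed that the finite clusters are critical at all times after the percolation threshold $p_c$. A similar picture holds on the complete graph \cite{Ra}, also for forest fires \cite{RT}, in which large clusters are emptied and can grow again. In all these examples, criticality is maintained by a continual stream of thin frozen or burnt clusters.

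Planar lattices behave differently. Benjamini and Schramm observed that Aldous' process does not exist on $\ZZ^2$ (see \cite{Al,BT}). Kiss, Manolescu and Sidoravicius \cite{KMS} proved a conjecture of van den Berg and Brouwer \cite{BB04}: after the infinite cluster is burnt, a fixed positive density of new sites is needed to percolate again. This rules out the forest fire in which only infinite clusters burn. One can instead freeze or burn clusters at a finite size $N$, as in \cite{BLN,Ki,BKN,BN22}. Van den Berg and Nolin \cite{BN17} found that the outcome is then sensitive to microscopic rules. If the sites on the boundary of a frozen cluster are allowed to turn black, narrow passages open, and in the diameter-frozen process they produce dense frozen clusters which are otherwise absent.

All these two-dimensional results rely on planar topology. On a slab of $\ZZ^3$, or on $\ZZ^2$ with long bonds, a path can go over a frozen cluster without touching it. A cluster which freezes just after $p_c$ has a very small density, so one may expect it to be almost harmless. This is indeed so for the removal of a barely supercritical cluster from $\ZZ^d$ with $d$ large \cite{ADKS}, or from many non-amenable graphs \cite{AST}. We prove that it is false for the following class of graphs.

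\begin{definition}\label{def:lattice}
A \emph{2D lattice} is a connected, locally finite graph $G=(V,E)$ with a map $\pi:V\to\CC$, not necessarily injective, such that:
\begin{itemize}
\item[(i)] a discrete subgroup $\Lambda\simeq\ZZ^2$ of $\CC$ acts on $G$ by automorphisms, with finitely many orbits, and $\pi(x\cdot v)=\pi(v)+x$;
\item[(ii)] for $\varrho=i$ or $\varrho=e^{2\pi i/3}$, some automorphism $\varphi$ of $G$ satisfies $\pi(\varphi(v))=\varrho\,\pi(v)$.
\end{itemize}
\end{definition}

Examples are the square and triangular lattices, the slabs $\ZZ^2\times\{0,\dots,k\}^{d-2}$, and $\ZZ^2$ with all edges of length at most $k$. The line graph of a 2D lattice is a 2D lattice, so we only consider site processes: the bond versions are special cases. We rescale $\pi$ so that edges have length at most $1$ and every point of $\CC$ is within distance $1$ of $\Lambda$. Distances and diameters are measured after projection by $\pi$, and $B_r$ is the set of sites within distance $r$ of $0$.

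\subsection{Results on general 2D lattices}

From now on $G$ is a 2D lattice, and $p_c\in(0,1)$ is its site percolation threshold. Our first result needs no assumption of invariance, measurability or adaptedness on the process.

\begin{theorem}\label{thm:frozen}
Frozen percolation does not exist on $G$. More precisely, almost surely there is no set $\mathcal B\subseteq V$ such that for all $v\in V$,
\begin{equation}\label{eq:rule}
v\in\mathcal B\iff v\text{ has no neighbor in an infinite component of }\{u\in\mathcal B:\tau_u<\tau_v\}.
\end{equation}
\end{theorem}

Let $\omega_p:=\{v:\tau_v\le p\}$, and let $\cC_\infty(p)$ be the union of the infinite components of $\omega_p$.

\begin{theorem}\label{thm:sdp}
There exists $\delta>0$ with the following property. Let $\xi$ be a site percolation with parameter $\delta$, independent of $(\tau_v)$. Almost surely, for every $p>p_c$, the set
$$\big(\omega_{p_c+\delta}\setminus\cC_\infty(p)\big)\cup\xi$$
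has no infinite component.
\end{theorem}

In particular, the threshold $\delta_c(p)$ of self-destructive percolation \cite{BB04} does not tend to $0$ as $p\searrow p_c$. For bond percolation on $\ZZ^d$ with $d$ large, the opposite is proved in \cite{ADKS}. In this respect, no slab of such a lattice behaves like the lattice itself.

The last result treats different boundary rules at once. Give each site an independent Poisson process of \emph{attempts} on $[0,1)$, with intensity $dt/(1-t)$, whose first point is $\tau_v$. A \emph{burning process} assigns to each site a right-continuous, piecewise constant trajectory (black or not, initially not black). It comes with a collection of \emph{fires} $(F,t)$, and obeys three rules.
\begin{itemize}
\item A site turns black only at one of its attempts. It does so at the first one, unless it or one of its neighbors has belonged to a fire by that time.
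\item A site stops being black only at a time when it belongs to a fire.
\item For a fire $(F,t)$, $F$ is a component of the set of sites which are black just before $t$, to which a site with an attempt at $t$ may be added. No site of $F$ is black at time $t$, and simultaneous fires are disjoint.
\end{itemize}
Counting frozen sites as not black, this covers diameter- and volume-frozen percolation with either boundary rule of \cite{BN17}, as well as forest fires.

\begin{theorem}\label{thm:fires}
There exist $\delta,c,C>0$ such that for all $1\le m\le N$, the following holds for all burning processes, outside an event of probability at most $C(m/N)^c$. If the fires that meet $B_N$ by time $p_c+\delta$ all have diameter at least $N$, then at most one fire meets $B_m$ by that time.

Consequently, there is almost surely no burning process in which all fires are infinite and all black clusters are finite at all times. In particular, the infinite-parameter forest fire does not exist on $G$.
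\end{theorem}

\begin{remark}~
\begin{itemize}
\item[(a)] Thus no choice of boundary rule produces, just after $p_c$, the stream of fires behind SOC on the tree. Theorem \ref{thm:fires} also applies to the Drossel--Schwabl model \cite{DS} with a small ignition rate $\zeta$: for $N=\zeta^{-1/3}$, with high probability no lightning hits $B_{2N}$ by time $p_c+\delta$.
\item[(b)] For planar lattices with enough symmetry, these conclusions are known from the works cited above and from \cite{BB06}. Aldous' existence problem on $\ZZ^d$, $d\ge3$ (see \cite{RST}), is not settled here.
\end{itemize}
\end{remark}

The three theorems follow from one statement, Theorem \ref{thm:barrier}: after a fixed small density of sites is added to critical percolation, a path still cannot cross a large critical circuit while avoiding its cluster. Two estimates take the place of planarity.

First, places where a long critical path passes over another one, without being connected to it, have an exponent larger than $2$. We obtain this from local modifications, in the spirit of the gluing lemma of \cite{DST}, and a count of the type introduced by Burton and Keane \cite{BK}. Reimer's inequality then gives the strict inequality, as it does for the planar six-arm event \cite{KSZ}.

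Second, the event that two clusters cross an annulus without coming close to each other also has an exponent larger than $2$. In the plane this is a six-arm event with four white arms. White arms carry no information here, and a different argument is needed.

The use of a minimal set of passages, and of arms with a defect, comes from \cite{KMS}, and the idea of summing over passages by an induction on scales comes from \cite{BN22}. In our version the induction is a single quadratic inequality.

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains notation and the counting lemma. Section \ref{sec:rsw} proves crossing estimates for critical percolation on $G$, including the first estimate above, and Section \ref{sec:gap} proves the second one. They are combined in Section \ref{sec:barrier}. In Section \ref{sec:proofs} we deduce Theorems \ref{thm:frozen}--\ref{thm:fires} and list some open questions.

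\section{Preliminary: critical percolation}\label{sec:prelim}

\subsection{Setting and notation}

Until Section \ref{sec:proofs}, a site is black if it belongs to $\omega:=\omega_{p_c}$, and white otherwise. The \emph{clusters of} $D\subseteq V$ are the components of $\omega\cap D$. Positive constants $c,C$ may change from line to line. They depend on $G$, and on parameters once these are fixed.

A unit disc contains a bounded number of sites, and two sites at bounded distance are at bounded graph distance. Fix $d_0\ge1$ such that any two sites at distance at most $1$ are joined by a path with at most $d_0$ edges, and set
$$\lambda:=d_0+3.$$
Paths are self-avoiding, and edges project to straight segments. If the projections of two paths meet, then the paths contain two sites at distance at most $1$.

Let $B_r(z):=\{v:|\pi(v)-z|\le r\}$, with inner boundary $\partial B_r(z)$, and let $A_{r,R}(z):=B_R(z)\setminus B_r(z)$. We omit $z$ when it is $0$. A \emph{crossing} of $A_{r,R}(z)$ is a path in it with one end adjacent to $B_r(z)$ and the other on $\partial B_R(z)$. The annulus is \emph{crossed} if it has a black crossing. A \emph{circuit} in it is a cycle whose projection has non-zero winding number around $z$. Let $Z_{r,R}(z)$ be the maximal number of disjoint black crossings, and
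$$M(R):=1+\sup\big\{\EE[Z_{r,2r}(z)]:\ z\in\CC,\ 1\le r\le R\big\}.$$

We use three standard tools. The Harris inequality states that two increasing events, or two decreasing events, are positively correlated \cite{Gr}. The BK--Reimer inequality states that $\PP(\cE\circ\cE')\le\PP(\cE)\PP(\cE')$ for events depending on finitely many sites, where $\circ$ denotes disjoint occurrence \cite{Re}. Finally, a percolation process on $\ZZ^2$ with a given finite range of dependence percolates if its marginals are close enough to $1$, and has no infinite sequence of distinct open points with steps of a given bounded length if they are close enough to $0$ \cite{LSS}.

\subsection{Touch points}

\begin{definition}
A site $v$ is an \emph{$\ell$-touch point} if $B_\ell(v)$ contains a black path $\gamma$ through $v$ with both ends on $\partial B_\ell(v)$, and a black path $\alpha$ from $B_\lambda(v)$ to $\partial B_\ell(v)$, which lie in different clusters of $B_\ell(v)$.
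\end{definition}

\begin{lemma}\label{lem:touch}
For all large $\ell$ and all $v$, $\ \PP(v\text{ is an $\ell$-touch point})\le CM(\ell)\,\ell^{-2}$.
\end{lemma}

\begin{proof}
Let $D:=B_{\ell/2}$ and $Z:=Z_{\ell/4,\ell/2}$. By periodicity, it suffices to show that the expected number of touch points in $B_{\ell/8}$ is at most $C\,\EE[Z]$.

Let $v$ be such a point. Stop $\alpha$ and both halves of $\gamma$ just before they leave $D$. Since $D\subseteq B_\ell(v)$, the stopped paths are in different clusters of $D$. Choose a path of bounded length from $v$ to the first site of $\alpha$. Turn its sites black in order, and stop as soon as $\gamma$ and $\alpha$ are connected in $D$. Let $w$ be the last site changed, and $\omega'$ the new configuration. The change is confined to a bounded neighborhood of $v$, so it is enough to prove that a given $\omega'$ arises from at most $CZ(\omega')$ sites $v$.

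By Menger's theorem, we can fix a set $\Pi$ of $Z(\omega')$ sites meeting all black crossings of $A_{\ell/4,\ell/2}$ in $\omega'$. Fix a cluster $\cC$ of $D$ in $\omega'$. For each pair $(v,w)$ in $\cC$ that arises as above, let $H$ be the component of $\cC\setminus\{w\}$ containing $v$. Then:
\begin{itemize}
\item $v$ lies on a black path in $\cC$ whose two ends are in $H\cap\Pi$ (a subpath of $\gamma$);
\item $v$ is joined to $w$ by a black path in $\cC$ of bounded length;
\item $H\cap\Pi\ne\cC\cap\Pi$, since $\alpha$ meets $\Pi$ and avoids $H$.
\end{itemize}
Consider two such triples $(v,w,H)$ and $(v',w',H')$. If $w=w'$, then $H$ and $H'$ are equal or disjoint. Suppose $w\ne w'$. If $w\notin H'$, the connected set $H'\cup\{w'\}$ avoids $w$, so it is contained in $H$ or disjoint from $H$. The case $w'\notin H$ is symmetric. If $w\in H'$ and $w'\in H$, the connected set $\cC\setminus H$ contains $w$ and avoids $w'$, so $H\cup H'=\cC$.

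Hence any two of the traces $H\cap\Pi$ are nested, disjoint, or cover $\cC\cap\Pi$. There are at most $4|\cC\cap\Pi|$ such traces, because complementing those which contain a fixed element gives a laminar family.

Now suppose that two triples have the same trace. Then $H$ and $H'$ are not disjoint and do not cover $\cC$. So either $w=w'$ or, after exchanging the triples if needed, $w\notin H'$ and $H'\cup\{w'\}\subseteq H$. In the second case, the path through $v$ has both ends in $H'$. Being self-avoiding, it stays in $H'\cup\{w'\}$. The short path from $v$ to $w$ must then pass through $w'$. In both cases $v$ and $v'$ are at bounded distance. So each trace accounts for boundedly many sites $v$, and we conclude by summing over $\cC$.
\end{proof}

\section{Crossing estimates and overpasses}\label{sec:rsw}

\begin{definition}
A \emph{strand} is a sequence of distinct black sites in which consecutive sites are adjacent, except for at most one \emph{jump} of length at most $\lambda$. A site $v$ is an \emph{$\ell$-overpass} if $B_\ell(v)$ contains
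\begin{itemize}
\item a black path $\gamma$ through $v$ with both ends on $\partial B_\ell(v)$, and
\item a strand which visits $B_\lambda(v)$, has both ends outside $B_{\ell-\lambda}(v)$, and avoids the cluster of $B_\ell(v)$ containing $\gamma$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:rsw}
For all large $r$ and $\ell$, all $z\in\CC$ and all $v\in V$:
\begin{itemize}
\item[(i)] $\PP(A_{r,2r}(z)\text{ is not crossed})\ge c$;
\item[(ii)] $\PP(v\text{ is an $\ell$-overpass})\le C\ell^{-2-c}$;
\item[(iii)] $\PP(A_{r,2r}(z)\text{ contains a black circuit})\ge c$.
\end{itemize}
\end{theorem}

By independence, (i) implies that for $1\le r<R$,
\begin{equation}\label{eq:arm}
\PP\big(A_{r,R}(z)\text{ is crossed}\big)\le C(r/R)^c.
\end{equation}
In particular $\omega$ has no infinite cluster.

For bond percolation on slabs, (i) and (iii) are due to Newman, Tassion and Wu \cite{NTW} (see also \cite{BS}), who note that their method extends to other graphs. We need site percolation in the generality of Definition \ref{def:lattice}, and we give a different proof, based on Lemma \ref{lem:touch}.

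\subsection{Convex hulls of paths}

Let $\cK$ be the set of compact convex subsets of $\{|z|\le2\}$ with diameter in $[\frac12,1]$. It is compact for the Hausdorff distance. We call $\cU\subseteq\cK$ \emph{transversal} if there exist $z_0$ with $|z_0|\le4$ and $\kappa\in(0,1)$ such that, whenever $|z-z_0|\le\kappa$, every curve with convex hull in $\cU$ meets every curve with convex hull in $z+\varrho\,\cU$.

\begin{lemma}\label{lem:hull}
For every $k\ge1$ there is a finite list $\fU_k$ of transversal families with the following property, for all large $s$ and all $x\in\CC$. A path which starts in $B_s(x)$ and has diameter larger than $s$ either has an initial segment with convex hull in $x+s\,\cU$ for some $\cU\in\fU_k$, or contains $k$ disjoint subpaths of diameter at least $s/10$.
\end{lemma}

\begin{proof}
Let $h_K(u):=\max_{w\in K}\langle w,u\rangle$, for $|u|=1$, be the support function of $K$. Let $\cS$ be the closed set of those $K\in\cK$ for which $\varrho K$ is a translate of $K$.

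\smallskip\noindent\textbf{Claim 1:} Every $K\in\cK\setminus\cS$ has a transversal neighborhood.

Choose $z_0$ so that $K$ and $z_0+\varrho K$ have the same Steiner point, that is, so that their support functions have the same first harmonic. The Steiner point of a convex set lies in it, so $|z_0|\le4$. The function $f:=h_K-h_{z_0+\varrho K}$ is non-zero, and orthogonal to $1$, $\cos$ and $\sin$. By the Sturm--Hurwitz argument, it takes alternating strict signs at four cyclically ordered directions $u_1,\dots,u_4$. Otherwise $f$ would be non-negative on an arc and non-positive on its complement, and a combination of $1,\cos,\sin$ with the same signs would not be orthogonal to it.

These four inequalities persist under small changes of the two convex sets. Take two curves whose hulls satisfy them. The extreme points of the first curve in directions $u_1,u_3$, and of the second in directions $u_2,u_4$, are four distinct points which alternate along the boundary of the convex hull of the union. So the curves meet.

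\smallskip\noindent\textbf{Claim 2:} If $K,K'\in\cS$ and $K\subseteq K'\subseteq\conv(K\cup\Delta)$, where $\Delta$ is a closed disc of radius $\frac1{10}$ centered at some $w\in K$, then $K'=K$.

The sets $K$ and $K'$ are invariant under the rotation by $\varrho$ around some points $o$ and $o'$. So $K$ contains a square or an equilateral triangle with center $o$ and circumradius at least $\frac14$, and hence the disc of radius $\frac18$ around $o$. It follows that $g:=h_{K'}-h_K$ vanishes where $\langle w-o,u\rangle\le0$, in particular on a closed half-circle. The function $g(u)-\langle o'-o,u\rangle$ is $\varrho$-invariant. For $u$ in some arc, both $u$ and $\varrho u$ are in the half-circle, so $\langle o'-o,u-\varrho u\rangle=0$ on this arc, and $o'=o$. Thus $g$ is $\varrho$-invariant. Every orbit meets the half-circle, so $g=0$.

\smallskip
By Claim 2 and compactness, there is $\ve>0$ such that if $K,K'\in\cK$ are within $\ve$ of $\cS$ and satisfy the inclusions of Claim 2, then $\diam K'<\diam K+\frac1{10k}$. By Claim 1, the sets at distance at least $\ve$ from $\cS$ are covered by finitely many transversal families. These form $\fU_k$.

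Translate the path by $-x$ and rescale it by $1/s$. For $0\le j\le2k$, let $t_j$ be the first time at which its diameter reaches $\frac12+\frac j{5k}$, and let $K_j$ be its hull up to that time. For $s\ge10k$, we have $K_j\in\cK$ and $\diam K_{j+1}\ge\diam K_j+\frac1{10k}$. If the first alternative fails, all the $K_j$ are within $\ve$ of $\cS$. Then the path moves by more than $\frac1{10}$ during each $[t_j,t_{j+1}]$. The even values of $j$ give the $k$ subpaths.
\end{proof}

\subsection{A finite-size criterion}

Let $L\ge20$, let $s$ be large, and set $\ell:=Ls/2$ and $n:=4Ls$. For $x\in\Lambda$ and $\cU\subseteq\cK$, a path has \emph{type} $(x,\cU)$ if it stays in $B_{Ls}(x)$, has both ends on $\partial B_{Ls}(x)$, and has a subpath with convex hull in $x+s\,\cU$. Let $Y(x,\cU)$ be the maximal number of disjoint black paths of this type. By symmetry, $Y(x,\cU)$ and $Y(x,\varrho\,\cU)$ have the same law as $Y(0,\cU)$.

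A crossing of $A_{n,2n}(z)$ has a site within distance $1$ of the circle of radius $3n/2$ around $z$. This site is within distance $s$ of some $x\in\lfloor s\rfloor\Lambda$, and both ends of the crossing are outside $B_{Ls}(x)$. Applying Lemma \ref{lem:hull} from this site, we get
\begin{equation}\label{eq:types}
Z_{n,2n}(z)\le\Big\lfloor\frac Wk\Big\rfloor+\sum_x\sum_{\cU\in\fU_k}Y(x,\cU),\qquad \EE[W]\le C_1L^2M(n).
\end{equation}
Here $x$ takes at most $CL^2$ values, $W$ is the maximal number of disjoint black paths of diameter at least $s/10$ in $B_{2n}(z)$, and $C_1$ depends only on $G$. The bound on $\EE[W]$ holds because each such path crosses one of $C_1L^2$ fixed annuli with radii $s/40$ and $s/20$.

Let $\cU$ be transversal, with constants $z_0$ and $\kappa$. Fix a basis $e_1,e_2$ of $\Lambda$, let $q:=\lfloor\kappa s/(2\max(1,|e_1|,|e_2|))\rfloor$, and regard $q\Lambda$ as a copy of the graph $\ZZ^2$. Choose $y\in\Lambda$ with $|y-sz_0|\le1$. Transversality gives the following.
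\begin{itemize}
\item[$(*)$] Let $x,x'\in q\Lambda$ be equal or neighbors, and let $\gamma,\gamma'$ have types $(x,\cU)$ and $(x'+y,\varrho\,\cU)$. Then some $v\in\gamma\cap B_{2s}(x)$ is within distance $1$ of $\gamma'$, and the four ends of the paths are outside $B_\ell(v)$.
\end{itemize}

\begin{lemma}\label{lem:criterion}
For every $a\ge1$ there exists $L=L(a)$ such that, for every transversal $\cU$, there exists $\eta>0$ with the following property. For all large $s$ and all integers $m\ge1$ with $M(n)\le am^2$,
$$\PP\big(Y(0,\cU)\ge m\big)\le1-\eta.$$
\end{lemma}

\begin{proof}
Call $x\in q\Lambda$ \emph{full} if $Y(x,\cU)\ge m$ and $Y(x+y,\varrho\,\cU)\ge m$. In that case, select two corresponding families $\mathcal A_x$ and $\mathcal A'_x$ of $m$ disjoint black paths. Let $b$ bound the number of sites in a unit disc, and call $x$ \emph{spoiled} if $B_{2s}(x)$ contains at least $m^2/(10b)$ $\ell$-touch points.

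Let $x,x'$ be full, equal or neighbors, with $x$ unspoiled. By $(*)$, each pair in $\mathcal A_x\times\mathcal A'_{x'}$ which is not connected gives a touch point in $B_{2s}(x)$. Each touch point is obtained from at most $b$ pairs. So more than $\frac9{10}$ of the pairs are connected, and one cluster contains the majority of both families. It follows that for two full unspoiled neighbors $x,x'$, the majorities of $\mathcal A_x$, $\mathcal A'_x$ and $\mathcal A_{x'}$ lie in the same cluster. An infinite path of full unspoiled points therefore gives an infinite black cluster.

Divide $q\Lambda$ into blocks of $h\times h$ points, where $h:=\lceil Ls/q\rceil$. A pair of adjacent blocks is \emph{good} if all its points are full, and at most $Tm^2$ touch points lie within distance $2s$ of them. In this paragraph, constants depend only on $G$. By Lemma \ref{lem:touch}, the second condition fails with probability at most $Ca/T$. In a good pair, the spoiled points are covered by $10bT$ discs of radius $4s$. They thus meet at most $CTs/q\le CTh/L$ rows and columns. If $CT/L<\frac12$, an infinite path of good pairs gives an infinite path of full unspoiled points, along the remaining rows and columns.

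The good pairs form a bond percolation on the lattice of blocks, whose range of dependence is bounded in terms of $G$. Choose $T$ large, then $L$, and then $\eta$ small. If $\PP(Y(0,\cU)\ge m)>1-\eta$, a union bound over the $2h^2\le C(L/\kappa)^2$ points shows that the probability of a good pair is strictly above the level that guarantees percolation. This probability is continuous in the percolation parameter. So there is an infinite cluster for some $p<p_c$, which is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rsw}}

\emph{The function $M$ is bounded.} Otherwise there are pairs $(n,z)$, with $M(n)\to\infty$, such that $1+\EE[Z_{n,2n}(z)]\ge M(n)/2$. Take $L=L(1)$, $k=\lceil4C_1L^2\rceil$ and $m=\lceil M(n)^{1/2}\rceil$. For $\cU\in\fU_k$, Lemma \ref{lem:criterion} and the BK inequality give $\PP(Y(0,\cU)\ge jm)\le(1-\eta)^j$, so that $\EE[Y(0,\cU)]\le m/\eta$. Then \eqref{eq:types} yields $M(n)/2\le1+M(n)/4+CM(n)^{1/2}$, a contradiction.

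\smallskip\noindent\emph{Proof of (i).} Take $a=\sup M$, $L=L(a)$, $m=1$ and $k=\lceil2C_1L^2a\rceil$. Then $\PP(W<k)\ge\frac12$, and each of the boundedly many events $\{Y(x,\cU)=0\}$ in \eqref{eq:types} has probability at least $c$. All these events are decreasing, so $\PP(Z_{n,2n}(z)=0)\ge c$ by the Harris inequality.

\smallskip\noindent\emph{Proof of (ii).} Split the strand at a site $u\in B_\lambda(v)$. One half has no jump. Together with $\gamma$ and the white sites, it certifies that $v$ is an $(\ell/2)$-touch point. The other half, with $u$ removed, is disjoint from these sites and has at most one jump. So it contains a black crossing of $A_{2\lambda,\sqrt\ell}(v)$ or of $A_{2\sqrt\ell,\ell/2}(v)$. The bound follows from Reimer's inequality, Lemma \ref{lem:touch} and \eqref{eq:arm}.

\smallskip\noindent\emph{Proof of (iii).} There is $c_1>0$ such that $\PP(Z_{n,2n}\ge1)\ge c_1$ for all large $n$. Indeed, if this probability were too small, it would remain so for some $p>p_c$. The points $x\in\lfloor n/2\rfloor\Lambda$ with $A_{n,2n}(x)$ crossed would then form a sparse finitely dependent process, and this excludes an infinite cluster at $p$.

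Take $L=20$ and $n=r/4$, and choose $k$ so that $\PP(W\ge k)\le c_1/2$. By \eqref{eq:types}, $\PP(Y(0,\cU)\ge1)\ge c$ for some $\cU\in\fU_k$. Let $(x_j)$ be a closed nearest-neighbor walk in $q\Lambda$, of bounded length, which follows once the circle of radius $3r/2$ around $z$, within distance $r/10$. By the Harris inequality, with probability at least $c$ there are black paths of all the types $(x_j,\cU)$ and $(x_j+y,\varrho\,\cU)$. By (ii), the probability that $B_{2r}(z)$ contains an $\ell$-overpass tends to $0$. If there is none, any two of these paths to which $(*)$ applies are connected inside the corresponding ball $B_\ell(v)$. The paths and balls attached to $x_j$ stay within $25s<r/10$ of $x_j$. We obtain a closed black walk in $A_{r,2r}(z)$ with winding number $1$, and it contains a circuit. \qed

\section{Gaps between crossing clusters}\label{sec:gap}

Let $\cG_{r,R}(z)$ be the event that two clusters of $A_{r,R}(z)$ both contain a crossing, and are at distance larger than $\lambda$ from each other. It implies the same event in every sub-annulus of width at least $1$.

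\begin{proposition}\label{prop:gap}
For all $1\le r<R$ and $z\in\CC$, $\ \PP(\cG_{r,R}(z))\le C(r/R)^{2+c}$.
\end{proposition}

The idea is to turn such a configuration, at bounded cost, into one with two macroscopic clusters whose contacts form a set of diameter of order $r$ near $z$. A pair of clusters has only one contact set, which determines both the location and the scale. So we can sum over both.

\begin{proof}
Let $D:=B_R$ and $|z|\le R/2$. For $t\le R/4$, a cluster of $D\setminus B_t(z)$ is \emph{spanning} if it is adjacent to $B_t(z)$ and meets $\partial D$. Let $\cG(t)$ be the event that two spanning clusters are at distance larger than $\lambda$. Let $Q$ be a large constant to be chosen, let $r$ be large, set $\rho:=64r$, and assume $Q\rho\le R/4$. In Steps 1--3, balls and annuli other than $D$ are centered at $z$, and constants do not depend on $Q$.

\smallskip\noindent\emph{Step 1: excluding other clusters.} Let
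$$\cG^*:=\cG(\rho)\setminus\big(\cG(\rho)\circ\{A_{\rho,Q\rho}\text{ is crossed}\}\big).$$
This event depends only on the sites outside $B_\rho$. On it, $D\setminus B_\rho$ has exactly two spanning clusters, which we label $X$ and $Y$ by a fixed rule. They are at distance larger than $\lambda$, and every other cluster adjacent to $B_\rho$ is contained in $B_{Q\rho}$. Since $\cG(r)\subseteq\cG(\rho)$, Reimer's inequality and \eqref{eq:arm} give
\begin{equation}\label{eq:step1}
\PP(\cG(r))\le\PP(\cG(r)\cap\cG^*)+CQ^{-c}\,\PP(\cG(\rho)).
\end{equation}

\noindent\emph{Step 2: separating the clusters in $D$.} Let $\hat X$ and $\hat Y$ be the clusters of $D$ containing $X$ and $Y$. On $\cG(r)\cap\cG^*$, both $X$ and $Y$ are connected to $B_{3r}$ in $D\setminus B_{2r}$, and they are not connected to each other in $D\setminus B_r$. Condition on the sites outside $B_{2r}$. The first property is then determined, and the second is decreasing. If moreover $A_{r,2r}$ is not crossed, then $\hat X\ne\hat Y$. The Harris inequality and Theorem \ref{thm:rsw}(i) give
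\begin{equation}\label{eq:step2}
\PP\big(\cG^*,\ \hat X\ne\hat Y,\text{ and both meet }B_{3r}\big)\ge c\,\PP(\cG(r)\cap\cG^*).
\end{equation}

\noindent\emph{Step 3: creating two contacts.} Condition now on the sites outside $B_\rho$ and on $\hat X$. Assume that $\cG^*$ holds, and that $\hat X$ meets $B_{3r}$ and avoids $Y$. Let $\bar X$ consist of $\hat X$ and its neighbors. Under the conditional law $\mu$, the sites of $B_\rho\setminus\bar X$ are independent and critical, and $\hat Y$ is increasing in them. For $t\in\{4r,16r\}$, let $\cI_t$ be the increasing event that some site of $\hat Y\cap A_{t-1,2t+1}$ is within distance $\lambda$ of $\hat X$.

\smallskip\noindent\textbf{Claim:} For every increasing event $\cE\subseteq\{\hat Y\text{ meets }B_{3r}\}$, we have $\mu(\cE\cap\cI_t)\ge c\,\mu(\cE)$.

\smallskip
Let $\cO$ be the event that $A_{t,2t}$ contains a circuit whose sites are all black or in $\bar X$. By Theorem \ref{thm:rsw}(iii) and the Harris inequality, $\mu(\cE\cap\cO)\ge c\,\mu(\cE)$. It remains to show that $\mu((\cE\cap\cO)\setminus\cI_t)\le C\mu(\cE\cap\cI_t)$.

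Let $\Sigma$ be the set of sites of $A_{t,2t}$ within distance $\lambda-1$ of $\hat X$, and take a configuration in $(\cE\cap\cO)\setminus\cI_t$. In it, $\hat Y$ avoids $\Sigma$. The projection of the circuit meets those of $\hat X$ and $\hat Y$. So three consecutive sites of the circuit are in $\Sigma$, and some site $u$ of the circuit is within distance $1$ of $\hat Y$. Since $\cI_t$ fails, $u\notin\Sigma$. Follow the circuit from $u$ in both directions until it reaches $\Sigma$. This gives two paths which share only $u$. They avoid $\bar X$, so they are black.

Take a path $\beta$ with at most $d_0$ edges from $u$ to $\hat Y$. By the choice of $\lambda$, it lies in $B_\rho\setminus\bar X$. Turn its sites black in order, starting from $u$, until $u$ is connected to $Y$. The new configuration is in $\cE\cap\cI_t$.

In this configuration, consider the sites that lie on every black path in $D$ from a fixed site of $Y$ to $\Sigma$. All such paths, stopped at $\Sigma$, visit them in the same order. The last changed site $w$ is one of them, because $\hat Y$ did not grow before $w$ was changed. Any of them that comes after $w$ lies on every black walk from $w$ to $\Sigma$. In view of the two paths from $u$, it lies on $\beta$. So the last of these sites is on $\beta$, and it locates the modification up to a bounded distance. Our map is thus boundedly many-to-one, and it changes boundedly many sites. This proves the Claim.

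\smallskip
Applying the Claim twice gives $\mu(\cI_{4r}\cap\cI_{16r})\ge c\,\mu(\hat Y\text{ meets }B_{3r})$. For two distinct clusters of $D$, define their \emph{contact set} as the set of sites of the second within distance $\lambda$ of the first. On $\cI_{4r}\cap\cI_{16r}$, the contact set of $(\hat X,\hat Y)$ has diameter at least $r$. It is contained in $B_{2Q\rho}$, since $\hat X\setminus B_{Q\rho}\subseteq X$ and $\hat Y\setminus B_{Q\rho}\subseteq Y$.

\smallskip\noindent\emph{Step 4: summing over locations and scales.} Call a cluster of $D$ \emph{large} if it meets both $B_{3R/4}(0)$ and $\partial D$. Each large cluster crosses one of boundedly many fixed annuli with radii $R/20$ and $R/10$. By Theorem \ref{thm:rsw}(i) and the BK inequality, the expected number of pairs of large clusters is bounded.

Let $P(r)$ be the expected number of ordered pairs of large clusters whose contact set has diameter in $[r,256Qr]$. Let $g(r)$ be the average of $\PP(\cG(r))$ over $z$ in the disc $\{|z|\le R/2\}$. For a given pair, the centers $z$ such that $B_{2Q\rho}(z)$ contains the contact set cover an area at most $C(Qr)^2$. Hence \eqref{eq:step1}, \eqref{eq:step2} and Step 3 give
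$$g(r)\le CQ^{-c}g(64r)+C(Qr/R)^2P(r).$$
Set $r_j:=64^{-j}R$ and $f_j:=64^{2j}g(r_j)$. We now fix $Q$ so large that $f_j\le\frac12f_{j-1}+CP(r_j)$, and we fix $j_0$ with $64^{j_0}\ge4Q$. The inequality holds for $j_0<j\le j_1$, provided $r_{j_1}$ exceeds a constant. Each pair contributes to boundedly many of the $P(r_j)$, and $f_{j_0}\le64^{2j_0}$. So
$$\sum_{j_0<j\le j_1}f_j\le C,$$
uniformly in $R$ and $j_1$. We can therefore fix $j_1$ such that for every large $R$, some $j\in(j_0,j_1]$ has $f_j\le\frac1{32}$.

Let $\nu(r,R):=\sup_{z'}\PP(\cG_{r,R}(z'))$. Given $z$, any $z'$ can be translated by $\Lambda$ to within distance $1$ of $z$, and then $\cG_{r_j/2,2R}(z')\subseteq\cG(r_j)$. Thus $\nu(r_j/2,2R)\le g(r_j)\le\frac12\big(\frac{r_j}{4R}\big)^2$ for the index $j$ just found. We have shown that for every large $R$, there is $R'\in[cR,R/2]$ with
$$\nu(R',R)\le\tfrac12(R'/R)^2.$$
We iterate this down to a radius of order $r$, which takes at least $c\log(R/r)-C$ steps. The events in the successive annuli are independent, and the proposition follows.
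\end{proof}

\section{Critical circuits are barriers}\label{sec:barrier}

Let $\sigma\subseteq V$ be a random set of \emph{added} sites. We assume that the pairs $(\mathbf 1_{v\in\omega},\mathbf 1_{v\in\sigma})$ are i.i.d., but $\sigma$ need not be independent of $\omega$.

\begin{definition}
Consider a black circuit in $A_{n,2n}$, and let $\cC$ be its cluster in $G$. The circuit is a \emph{barrier at scale $n$} if every path in $\omega\cup\sigma$ from $B_{n/2}$ to $V\setminus B_{3n}$ visits $\cC\setminus\sigma$.
\end{definition}

\begin{theorem}\label{thm:barrier}
There exist $\delta_0,c,C>0$ such that if $\PP(v\in\sigma)\le\delta_0$, then for all $n\ge1$,
$$\PP\big(\text{some black circuit in $A_{n,2n}$ is not a barrier at scale $n$}\big)\le Cn^{-c}.$$
\end{theorem}

Let $\ell$ be a large constant, to be chosen at the end. We may assume $n\ge200\ell$. A site $v$ is \emph{weak} if it is an $\ell$-overpass or if $B_\ell(v)$ meets $\sigma$. This depends only on the sites in $B_\ell(v)$.

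\subsection{Cutting the cluster at weak sites}

This subsection is deterministic. Suppose that a black circuit in $A_{n,2n}$, with cluster $\cC$, is not a barrier. Let $\gamma$ be a path in $\omega\cup\sigma$ from $B_{n/2}$ to $V\setminus B_{3n}$ which avoids $\cC\setminus\sigma$.

A \emph{chain} is a sequence of sites in which consecutive sites are at distance at most $\lambda$. Let $\Omega:=\{3n/4<|z|\le5n/2\}$. A \emph{loop} is a closed chain of sites of $\cC$ located in $\Omega$, whose polygon has non-zero winding number around $0$.

\begin{lemma}\label{lem:weak}
Every loop passes within distance $12\ell$ of a weak site.
\end{lemma}

\begin{proof}
Call $u\in\cC$ \emph{deep} if it lies on a strand in $\cC$ whose two halves, seen from $u$, both leave $B_{2\ell}(u)$. We first replace the loop $(u_i)$ by a closed chain of deep sites.

Let $\alpha_i$ be a path in $\cC$ from $u_i$ to the outside of $B_{13\ell}(u_i)$. Let $\beta_i$ be its portion between the first exit from $B_{5\ell}(u_i)$ and the first exit from $B_{10\ell}(u_i)$. Then $\diam\beta_i>4\ell$, and the strand $\alpha_i$ shows that all sites of $\beta_i$ are deep.

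If $\beta_i$ and $\beta_{i+1}$ are disjoint, we join them as follows. Go back along $\alpha_i$ from $\beta_i$ to $u_i$, jump to $u_{i+1}$, and follow $\alpha_{i+1}$ up to $\beta_{i+1}$. From this sequence, extract a strand which meets $\beta_i$ and $\beta_{i+1}$ only at its ends. Every site $u$ of this strand is deep, since the strand can be prolonged inside $\beta_i$ and inside $\beta_{i+1}$ until it leaves $B_{2\ell}(u)$.

We obtain a closed chain of deep sites whose $i$-th piece stays in $B_{11\ell}(u_i)$. It has the same winding number as the loop, so its polygon meets the projection of $\gamma$. Hence some $v\in\gamma$ is within distance $\lambda$ of a deep site, and within $12\ell$ of the loop. If $B_\ell(v)$ does not meet $\sigma$, the portion of $\gamma$ through $v$ in $B_\ell(v)$ is black and avoids $\cC$. Then $v$ is an $\ell$-overpass. In both cases $v$ is weak.
\end{proof}

For $R=2^hr$ with $h\ge1$, divide $A_{r,R}(z)$ into $h$ dyadic annuli. Let $\cG'_{r,R}(z)$ be the event that one can remove at most four of them, so that the event $\cG$ of Section \ref{sec:gap} holds in each maximal annulus that remains. By Proposition \ref{prop:gap} and independence,
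\begin{equation}\label{eq:defect}
\PP\big(\cG'_{r,R}(z)\big)\le Ch^4\,2^{-(2+c)h}.
\end{equation}

A set of sites $S$ is \emph{admissible} in a region $U\subseteq\CC$ if the following holds whenever $r\ge100\ell$, $R=2^hr$ with $h\ge1$, and the closed disc of radius $2R$ around $z$ lies in $U$:
$$S\text{ meets }B_{r/2}(z)\text{ and avoids }A_{r/2,2R}(z)\quad\Longrightarrow\quad\cG'_{r,R}(z)\text{ occurs}.$$

\begin{lemma}\label{lem:minimal}
There is a set of weak sites which is admissible in $\Omega$ and contains a site within distance $12\ell$ of $A_{n,2n}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:weak}, there is a minimal finite set $S$ of weak sites such that every loop passes within $12\ell$ of $S$. The circuit is a loop, which gives the second property.

Take $z,r,R$ as in the definition, with $x\in S\cap B_{r/2}(z)$ and $S\cap A_{r/2,2R}(z)=\emptyset$. In this proof, balls and annuli are centered at $z$, and $A:=A_{r,R}$. Divide $\cC\cap A$ into \emph{classes}, two sites being in the same class if a chain in $\cC\cap A$ joins them. A class is \emph{long} if it has a site in $B_{r+\lambda}$ and a site outside $B_{R-\lambda}$.

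We show that there are two long classes. By minimality, some loop stays at distance larger than $12\ell$ from $S\setminus\{x\}$. It passes within $12\ell$ of $x$, so it visits $B_r$. It is not contained in $B_R$, since it winds around $0$. Each maximal run of the loop in $B_R$ which visits $B_r$ starts and ends in a long class. If there were only one long class, we could replace each such run by a chain in $\cC\cap A$ with the same ends. This takes place in a disc not containing $0$, so the winding number is unchanged. The new loop avoids $B_r$, and $A$ is at distance larger than $12\ell$ from $S$. So the new loop does not pass within $12\ell$ of $S$, a contradiction.

Let $\mathcal X$ be a long class. It is a union of clusters of $A$. Each of them is adjacent to $B_r$ or meets $\partial B_R$, because $\cC$ is connected and not contained in $A$. Let $t$ be the largest distance from $z$ reached by those adjacent to $B_r$, with $t=r$ if there are none. Then $\mathcal X$ contains a black crossing of every sub-annulus with outer radius less than $t$. If $t+\lambda<R$, then $\mathcal X$ has a site in $A_{t,t+\lambda}$, since it is long. The cluster of this site must meet $\partial B_R$. So $\mathcal X$ also contains a black crossing of every sub-annulus with inner radius larger than $t+\lambda$.

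The range of radii $[t,t+\lambda]$ meets at most two dyadic annuli. Remove these annuli for each of two long classes. Distinct classes are at distance larger than $\lambda$, so $\cG$ holds in every annulus that remains.
\end{proof}

\subsection{Proof of Theorem \ref{thm:barrier}}

Let $K\ge128$ be a power of $2$, and $s_k:=2\ell K^k$. Let $E_k(z)$ be the event that some set of weak sites meets $B_{s_k}(z)$ and is admissible in the closed disc of radius $10s_k$ around $z$. Only the part of the set inside this disc matters, so $E_k(z)$ depends only on the sites in $B_{11s_k}(z)$. Set $e_k:=\sup_z\PP(E_k(z))$.

In the disc of radius $5s_{k+1}$ around $z$, choose at most $CK^2$ points $z_i$ such that every point of the disc is within $s_k$ of one of them. Suppose that $E_{k+1}(z)$ holds, with a set $S$. Then $E_k(z_i)$ holds whenever $S$ meets $B_{s_k}(z_i)$. This is the case for some $i$ with $|z_i-z|\le2s_{k+1}$, and there are two possibilities.
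\begin{itemize}
\item If $S$ avoids $A_{32s_k,2s_{k+1}}(z_i)$, then $\cG'_{64s_k,s_{k+1}}(z_i)$ holds. This event is independent of $E_k(z_i)$.
\item Otherwise, $E_k(z_j)$ holds for some $j$ with $|z_j-z_i|>31s_k$. This event is also independent of $E_k(z_i)$.
\end{itemize}
By \eqref{eq:defect}, with constants depending only on $G$,
$$e_{k+1}\le C(\log K)^4K^{-c}\,e_k+CK^4\,e_k^2.$$
Fix $K$ so that the first coefficient is at most $\frac14$. The event $E_0(z)$ requires a weak site in $B_{2\ell}(z)$, so Theorem \ref{thm:rsw}(ii) gives $e_0\le C\ell^{-c}+C\delta_0\ell^2$. Choose $\ell$ large, and then $\delta_0$ small, so that $CK^4e_0\le\frac14$ for the constant in the recursion. By induction, $e_k\le2^{-k}e_0$.

Finally, let $k$ satisfy $s_k\le n/100<s_{k+1}$. If some circuit is not a barrier, Lemma \ref{lem:minimal} shows that $E_k(z)$ holds for one of at most $CK^2$ fixed points $z$ within $7s_k$ of $A_{n,2n}$. (The discs of radius $10s_k$ around these points lie in $\Omega$.) This has probability at most $C2^{-k}\le Cn^{-c}$. \qed

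\section{Frozen percolation and forest fires}\label{sec:proofs}

\subsection{Proofs of the main results}

Let $\sigma$ be as in Theorem \ref{thm:barrier}. For $1\le m\le R$,
\begin{equation}\label{eq:many}
\PP\big(\text{there is no barrier at any scale }n\in[m,R]\big)\le C(m/R)^c.
\end{equation}
To see this, consider the powers $n$ of $2$ in $[\sqrt{mR},R]$. The annuli $A_{n,2n}$ are disjoint, so by Theorem \ref{thm:rsw}(iii), one of them contains a black circuit except with probability $C(m/R)^c$. The errors in Theorem \ref{thm:barrier} add up to at most $C(mR)^{-c}\le C(m/R)^c$. In particular, there are almost surely barriers at arbitrarily large scales.

\begin{proof}[Proof of Theorem \ref{thm:frozen}]
Take $\sigma:=\omega_{p_c+\delta_0}\setminus\omega$. Almost surely, $\omega$ has no infinite component, every $\omega_t$ with $t>p_c$ has one, and there are barriers at arbitrarily large scales. Suppose that $\mathcal B$ satisfies \eqref{eq:rule}. Then $\omega\subseteq\mathcal B$.

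Let $t\in(p_c,p_c+\delta_0]$. The set $\mathcal B\cap\omega_t$ has an infinite component, since otherwise \eqref{eq:rule} would give $\omega_t\subseteq\mathcal B$. Such a component meets the cluster of every sufficiently large barrier, and so contains it. Hence it is unique, and we call it $\Gamma_t$.

For $t<t'$ in this interval, $\Gamma_t\subseteq\Gamma_{t'}$. A site $v\in\Gamma_{t'}\setminus\Gamma_t$ adjacent to $\Gamma_t$ would have $\tau_v>t$, which \eqref{eq:rule} forbids. So $\Gamma_t$ does not depend on $t$. Letting $t\searrow p_c$, we find an infinite connected subset of $\omega$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sdp}]
Take $\delta:=\delta_0/2$ and $\sigma:=(\omega_{p_c+\delta}\setminus\omega)\cup\xi$. Since $\cC_\infty(p)$ increases with $p$, we may assume $p\le p_c+\delta$. An infinite component of $\omega_p$ meets the cluster $\cC$ of every sufficiently large barrier, so $\cC\subseteq\cC_\infty(p)$. The set in the statement is thus a subset of $\omega\cup\sigma$ which avoids $\cC\setminus\sigma$, for barriers at arbitrarily large scales. It contains no infinite path.
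\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fires}]
Let $\sigma$ be the set of sites with an attempt in $(p_c,p_c+\delta]$, where $\delta$ is chosen so that $\sigma$ has density at most $\delta_0$. We may assume that $N/m$ is large. Set $R:=\sqrt{mN}$ and $R':=\sqrt{mR}$. By \eqref{eq:arm} and \eqref{eq:many}, except with probability $C(m/N)^c$, neither $A_{R,N/3}$ nor $A_{2R',R-1}$ is crossed in $\omega$, and there is a barrier at some scale $n\in[2m,R']$. Its cluster $\cC$ is then contained in $B_{R-1}$.

Consider a burning process satisfying the hypothesis. A fire at a time $t\le p_c$ is a connected subset of $\omega$. If it met $B_R$, it would have diameter at least $N$ and cross $A_{R,N/3}$. So no such fire meets $B_R$, and all of $\cC$ is black at time $p_c$. It stays so until the first time $T$, possibly infinite, at which one of its sites stops being black. At that time a single fire $(F_0,T)$ contains all of $\cC$.

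Let $(F,t)$ be a fire meeting $B_m$, with $t\le p_c+\delta$. Then $t>p_c$, $F\subseteq\omega\cup\sigma$, and $F$ joins $B_{n/2}$ to $V\setminus B_{3n}$. So $F$ contains a site $v\in\cC\setminus\sigma$. Since $v$ has no attempt in $(p_c,p_c+\delta]$, it is black just before $t$ and not at $t$, and it stops being black at most once in this interval. Hence $t=T$ and $F=F_0$. This proves the first assertion.

Let $N\to\infty$ and then $m\to\infty$. Almost surely, a burning process whose fires are all infinite has at most one fire by time $p_c+\delta$. It has none by time $p_c$, so it has none by some time $t>p_c$. The black set at time $t$ is then $\omega_t$, which has an infinite cluster.
\end{proof}

\subsection{Remarks and open questions}

The barriers are effective only up to time $p_c+\delta$, and the later evolution can depend on the lattice. For instance, suppose $p_c<\frac12$, and consider the modified diameter-frozen process of \cite{BN17}. For small $\ve$, the sites with $\tau_v\in(p_c+\ve,2p_c+2\ve]$ percolate. Every path of such sites with diameter at least $N$ contains a site which freezes during that interval. So on these lattices, clusters do freeze at times bounded away from both $p_c$ and $1$.

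The rotation in Definition \ref{def:lattice} is used only to prove Theorem \ref{thm:rsw}. We expect Theorems \ref{thm:frozen}--\ref{thm:fires} to hold without it.

Our constants depend on $G$, and we have no useful control of $\delta$ as the thickness of a slab grows. How does the best $\delta$ in Theorem \ref{thm:sdp} behave in that limit? Theorem \ref{thm:frozen} shows that if frozen percolation exists on $\ZZ^d$ for some $d\ge3$, it cannot be obtained by first constructing it on slabs.

\end{document}
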